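# Stability of the Spectral Gap for Free Lattice Bosons

Claude

*Autonomous unpublished manuscript*

## Introduction

### A short history of gap stability

A lattice Hamiltonian is gapped when its ground state is separated from the rest of the spectrum uniformly in the volume. A weak local interaction is expected to leave such a gap open. Its total size grows with the volume, however, so ordinary perturbation theory does not apply.

Stability was first proved around classical Hamiltonians [KT], and later around frustration-free ones [BHM, MZ]. Hastings [H] and De Roeck and Salmhofer [DS] then proved it around gapped free fermions with arbitrary short-range hopping (see also [Ko]). These fermionic proofs use bounded interactions or a convergent perturbation series.

Bosons have neither. A quartic interaction is not even form-bounded by a quadratic Hamiltonian, and its perturbation series generally diverges. Two special structures have been used to get around this.

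- For a real Schrödinger operator with a potential depending on positions, one has a positive path measure [GJS, AKKR].
- Yarotsky [Y] and Del Vecchio, Fröhlich and Pizzo [DFP] allow unbounded perturbations, provided they are relatively bounded by a classical or on-site Hamiltonian with a product ground state.

### Recent developments

Lohmann [L] built a cluster expansion for complex Gaussian covariances. It applies to the small field part of the Bose gas and to a time-discretised approximation. Clustering at high temperature is known for Bose–Hubbard models [TKG]. Equilibrium states of the Bose gas and clustering in the Holstein model are studied in [GP] and [R]. To our knowledge, the bosonic counterpart of [H, DS] has remained open.

We prove it here for polynomial interactions. **A gapped short-range quadratic Hamiltonian keeps a unique ground state, and almost all of its gap, under any weak local interaction whose terms have degree at most four and are bounded below.** Hopping and pairing may be complex and need not be small. The interaction may mix positions and momenta. The theorem also allows fermions, electron–phonon couplings, and a class of interactions of any degree. It comes with exponential clustering, uniformly down to zero temperature.

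Several ingredients of the proof are known. We use the forest formula [BK, AR] and bound trees by operator norms without separating large and small fields, as in [MR]. Weakened covariances are realised on a larger Hilbert space and estimated by Hölder's inequality, as was done for fermions in [BP]. Controlling derivatives by complex translations of the field is classical [GK]. The gap is deduced from decay in imaginary time, as in [DS].

The new ingredient is a three-level system, or *clock*, attached to each tree line. It records the time order of the two ends of the line. All the unbounded insertions of a tree can then be moved back into the generator of a semigroup, where only a lower bound on the real part is needed.

### Plan of the paper

Section 1 defines the model and states the theorem. Section 2 collects standard tools. Section 3 reduces the theorem to bounded interactions that are stable under translations of the fields. Section 4 constructs the expansion, and Section 5 proves its convergence.

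## 1. The model

### 1.1 Free Hamiltonians

Fix $M\ge2$ and $\Delta>0$. Let $\Lambda$ be a finite metric space whose balls of radius $s$ have at most $M(1+s)^M$ points, for instance a subset of $\mathbb Z^d$ or a discrete torus.

Each site carries between 2 and $M$ fields, grouped into position–momentum pairs and Majorana pairs. We write $\Phi=(R,\gamma)$, with
$$[R_a,R_b]=iJ_{ab},\qquad \{\gamma_a,\gamma_b\}=2\delta_{ab},$$
where $J$ is the standard symplectic matrix. The site of the index $a$ is $x_a$, and $\gamma_S$ is the ordered product of the $\gamma_a$, $a\in S$. The space of Schwartz vectors is $\mathcal S$. All tensor products are graded by fermion parity.

**Definition 1.1.** The Hamiltonian
$$H_0=\tfrac12R\cdot K_BR+\tfrac i4\gamma\cdot K_F\gamma$$
is *$(M,\Delta)$-free* if

- $K_B$ is real, symmetric and positive definite, and $K_F$ is real and antisymmetric,
- their entries are bounded by $Me^{-|x_a-x_b|/M}$,
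- the matrix $L=iJK_B\oplus iK_F$ has no spectrum in $(-\Delta,\Delta)$.

Conjugation by $K_B^{1/2}\oplus1$ makes $L$ Hermitian, and its positive eigenvalues are the one-particle energies. The last condition therefore says that $H_0$ has a unique ground state with gap at least $\Delta$. It gives $\Delta|v|\le|K_B^{1/2}JK_B^{1/2}v|$, hence $K_B\ge\Delta^2/\|K_B\|$, and
$$\|(z-L)^{-1}\|\le C/\operatorname{dist}(z,\operatorname{spec}L).\tag{1}$$
Constants $C$ never depend on $\Lambda$ or on the inverse temperature $\beta$.

### 1.2 Interactions

Let $X_x$ be the ball of radius $M$ around $x$, and $\mathcal N_x=1+\sum_{x_a\in X_x}R_a^2$. Derivatives of a polynomial in $R$ are defined by $P(R+u)=\sum_\alpha u^\alpha\partial^\alpha P/\alpha!$.

**Definition 1.2.** A family of symmetric operators $(V_x)_{x\in\Lambda}$ is *admissible with modulus* $c:(0,1]\to(0,\infty)$ if
$$V_x=Q_x+\sum_{|S|\text{ even}}P_{x,S}\,\gamma_S$$
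involves only the fields of $X_x$, and

- $Q_x$ and $P_{x,S}$ are polynomials in $R$ with degree and coefficients bounded by $M$,
- $Q_x\ge0$ on $\mathcal S$,
- each $P$ of the form $\partial^\alpha Q_x$ with $\alpha\ne0$, or $\partial^\alpha P_{x,S}$ with any $\alpha$, satisfies

$$|\langle\psi,P\psi\rangle|\le\langle\psi,(\eta Q_x+c(\eta)\mathcal N_x)\psi\rangle,\qquad\psi\in\mathcal S,\quad 0<\eta\le1.\tag{2}$$

Sums of even powers of real linear forms in $R$ give examples of any degree. In degree four, condition (2) is automatic.

**Lemma 1.1.** *Let $V_x=V_x'+V_x''$ be symmetric polynomials in the fields of $X_x$, with coefficients bounded by $M$. Suppose that $V'_x$ is a polynomial in $R$ of degree at most four with $V_x'\ge-M\mathcal N_x$, and that $V_x''$ is even in $\gamma$ and of degree at most two in $R$. Then, for a larger value of $M$, the family is admissible with $c(\eta)=C\eta^{-3}$.*

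**Proof.** Take $Q_x=V'_x+M\mathcal N_x$. Polynomials of degree at most two are form-bounded by $C\mathcal N_x$, so only the first derivatives of $Q_x$ need to be checked. Translating $R_a$ by $\pm1/\eta$ is a unitary conjugation and preserves positivity. Taylor's formula then gives
$$0\le Q_x\pm\eta^{-1}\partial_aQ_x+C\eta^{-4}\mathcal N_x,$$
which is (2). ∎

The lower bound is the minimal one. If a bosonic term $V_x$ obeys no bound $V_x\ge-C\mathcal N_x$, then $H_0+\lambda V_x$ is unbounded below for every $\lambda>0$.

### 1.3 The main theorem

A *Weyl monomial* is an operator $A=e^{i\xi\cdot R}\gamma_S$ with $\xi$ real. Let $I_A$ be a non-empty set containing the indices that occur in $A$, and $n_A=|I_A|$. The support of $A$ is the set of sites of $I_A$. We put
$$\|A\|_*=\exp\big(C_0\,n_A(|\xi|_1+|S|)\big).$$

**Theorem 1.1.** *Fix $M$, $\Delta$, $c$, $\beta_0>0$ and $0<m<\Delta$. There are $\lambda_0,\mu,C_0>0$, depending only on these data, with the following property. Let $H_0$ be $(M,\Delta)$-free, let $(V_x)$ be admissible with modulus $c$, and let $0<\lambda\le\lambda_0$. Then $H_0+\lambda\sum_xV_x$ is bounded below on $\mathcal S$, and its Friedrichs extension $H$ satisfies:*

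1. *The lowest eigenvalue $E_0$ of $H$ is simple, and there is no spectrum in $(E_0,E_0+m)$.*
2. *In the Gibbs state at any $\beta\ge\beta_0$, and in the ground state, Weyl monomials obey*
$$|\langle AB\rangle-\langle A\rangle\langle B\rangle|\le4e^2\|A\|_*\|B\|_*\,e^{-\mu\operatorname{dist}(A,B)}.$$
3. *In the same states, replacing the $V_x$ with $x\in\Lambda'\subset\Lambda$ by other admissible terms changes $\langle A\rangle$ by at most $4e\|A\|_*e^{-\mu\operatorname{dist}(A,\Lambda')}$.*

The theorem covers optical phonons in a magnetic field with quartic anharmonicity, and bosonic bands with pairing and Kerr or Hubbard repulsion. It also covers gapped band insulators with Holstein or Su–Schrieffer–Heeger coupling to dispersive optical phonons.

## 2. The toolbox

### 2.1 The free covariance

Let $Z_0=\operatorname{Tr}e^{-\beta H_0}$, and let $\langle\cdot\rangle_0$ be the Gibbs state of $H_0$. It satisfies Wick's rule, with covariance
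$$G_{ab}(t)=Z_0^{-1}\operatorname{Tr}\big(e^{-(\beta-t)H_0}\Phi_ae^{-tH_0}\Phi_b\big),\qquad0\le t\le\beta.$$
We write $|t|_\beta=\operatorname{dist}(t,\beta\mathbb Z)$.

**Lemma 2.1.** *The function $G$ extends to an entire function. For $0<m'<\Delta$ there are $C,\mu>0$ such that, for $\beta\ge\beta_0$, $-1\le t\le\beta$ and $j\le2$,*
$$|G^{(j)}_{ab}(t)|\le Ce^{-m'|t|_\beta-2\mu|x_a-x_b|}.$$

**Proof.** Since $[H_0,\Phi]=-L\Phi$, we have $G(t)=e^{-tL}G(0)$. Cyclicity of the trace gives $G(\beta)=G(0)^{\mathsf T}$. The commutation relations then show that the bosonic and fermionic blocks of $G(t)$ are
$$\frac{e^{-tL}}{1-e^{-\beta L}}\,iJ\qquad\text{and}\qquad\frac{2e^{-tL}}{1+e^{-\beta L}}.$$
The mixed blocks vanish.

Write these as Cauchy integrals over two fixed rectangles that surround $\pm[\Delta,\|L\|]$ and lie in $|\operatorname{Re}z|\ge m'$. On these contours,
$$|z^je^{-tz}/(1\mp e^{-\beta z})|\le Ce^{-m'|t|_\beta}.$$
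By Schur's test, conjugating $L$ by the diagonal matrix $e^{2\mu|x_a-y|}$ changes it by $O(\mu)$ in norm, for any site $y$. For small $\mu$, (1) and a Neumann series give the Combes–Thomas bound $|(z-L)^{-1}_{ab}|\le Ce^{-2\mu|x_a-x_b|}$ on the contours. ∎

### 2.2 Forest formula

**Theorem 2.1** [BK, AR]. *Let $Y$ be a finite set, and $f$ a smooth function of the off-diagonal entries of a symmetric matrix $w$ on $Y$ with unit diagonal. Let $\mathbf 1$ be the matrix of ones. Then*
$$f(\mathbf 1)=\sum_{F}\int_{[0,1]^F}dy\;(\partial_Ff)(w^F(y)),\qquad\partial_F=\prod_{\ell\in F}\frac{\partial}{\partial w_\ell},$$
*where $F$ runs over the forests on $Y$. For $v\ne v'$, the entry $w^F_{vv'}(y)$ is the minimum of $y_\ell$ along the path from $v$ to $v'$, or $0$ if there is no path. The matrix $w^F(y)$ is positive semidefinite.*

### 2.3 Polymer gases

Consider a family of non-empty subsets $Y$ of a finite set, called polymers, with complex activities $z(Y)$ and weights $d(Y)\ge0$. Let $\Xi$ be the sum of $\prod z(Y)$ over all families of disjoint polymers. A cluster is a set of polymers whose overlap graph is connected.

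**Theorem 2.2** [KP]. *Suppose that $\sum_{Y\ni v}|z(Y)|e^{|Y|+d(Y)}\le1$ for every $v$. Then $\Xi\ne0$, and $\log\Xi=\sum_{\mathcal C}\varphi(\mathcal C)$ is a sum over clusters. Each $\varphi(\mathcal C)$ is a holomorphic function of the activities of the polymers in $\mathcal C$ alone. For every polymer $Y$,*
$$\sum_{\mathcal C\text{ overlapping }Y}|\varphi(\mathcal C)|\,e^{\sum_{Y'\in\mathcal C}d(Y')}\le|Y|.$$

## 3. Regularisation

### 3.1 Stable interactions

A *shift of size $r$* is a pair $U=(u,\theta)$ of the following kind.

- The $u_a$, one for each bosonic index, are complex numbers with $|u_a|\le r$.
- The $\theta_a$, one for each fermionic index, are odd operators on an auxiliary finite-dimensional graded Hilbert space. They satisfy $\|\theta_a\|\le r$ and $\{\theta_a,\theta_b\}=0$ for all $a,b$.

**Definition 3.1.** A bounded self-adjoint operator $W$ is *$r$-stable on $X$* if it has a representation in the fields of $X$,
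$$W=\sum_{|S|\text{ even}}\int e^{i\xi\cdot R}\gamma_S\,d\nu_S(\xi),\qquad\int e^{r|\xi|_1}d|\nu_S|<\infty,\tag{3}$$
such that $\operatorname{Re}W(\Phi+U)\ge-1$ for every shift of size $r$. Here the $\nu_S$ are complex measures, and $W(\Phi+U)$ is obtained by substituting $R+u$ and $\gamma+\theta$ in (3).

The next theorem contains no bound on the norm of the interaction. This is what will allow us to pass to unbounded operators.

**Theorem 3.1.** *Given $M,\Delta,\beta_0$ and $0<m<\Delta$, there are $r,\mu,C_0>0$ with the following property. Let $H_0$ be $(M,\Delta)$-free and $\beta\ge\beta_0$. Let $H=H_0+\sum_xW_x$, where $W_x$ is $r$-stable on $X_x$ and $\langle W_x\rangle_0\le1$. Put $\tau=\beta/\lceil\beta\rceil$. For $t\in\tau\mathbb Z\cap[0,\beta)$ and Weyl monomials $A,B$,*
$$\left|\frac{\operatorname{Tr}(e^{-(\beta-t)H}Ae^{-tH}B)}{\operatorname{Tr}e^{-\beta H}}-\langle A\rangle\langle B\rangle\right|\le4e^2\|A\|_*\|B\|_*\,e^{-m|t|_\beta-\mu\operatorname{dist}(A,B)}.\tag{4}$$
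*Replacing the $W_x$ with $x\in\Lambda'$ by other such operators changes $\langle A\rangle$ by at most $4e\|A\|_*e^{-\mu\operatorname{dist}(A,\Lambda')}$.*

Sections 4 and 5 contain its proof. We first deduce Theorem 1.1 from it.

### 3.2 Bounded approximations

**Lemma 3.1.** *Fix $r$. Let $\varepsilon>0$, and then $\lambda>0$, be small enough in terms of $r$, $M$ and $c$. Then $\lambda V_x+\varepsilon\mathcal N_x\ge0$. If $h_x$ is its Friedrichs extension, the operator*
$$W^\delta_x=\delta^{-1}(1-e^{-\delta h_x})$$
*is $r$-stable on $X_x$ for every $0<\delta\le1$.*

**Proof.** We work on the Hilbert space of $X_x$ and drop the subscript $x$.

*Form bounds.* For a shift $U$ of size $3r$, substitution in the polynomial $h$ gives
$$h(U)=\lambda Q+\varepsilon\mathcal N(R+u)+\lambda P_U.$$
The remainder $P_U$ is a sum of boundedly many terms $P\otimes O$, where $P$ satisfies (2) and $O$ is a matrix of norm at most $C_r$. Splitting $P$ and $O$ into real and imaginary parts bounds each such form by $4\|O\|(\eta Q+c(\eta)\mathcal N)$. With $\eta$ small, $P_U$ is thus form-bounded by $\frac12Q+C_r\mathcal N$.

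Moreover $\operatorname{Re}\mathcal N(R+u)\ge\frac12\mathcal N-3|u|_2^2$. Choosing first $\varepsilon$ and then $\lambda$ small, we obtain $h\ge0$ and
$$\operatorname{Re}h(U)\ge\tfrac12\lambda Q+\tfrac14\varepsilon\mathcal N-\tfrac12.\tag{5}$$

The form $h(U)$ is also bounded by $C_r(Q+\mathcal N)$. It therefore extends to a closed sectorial form on the form domain of $Q+\mathcal N$, with a sector independent of $U$. These forms are a holomorphic family in $u$. By [Ka, Chapters VII and IX], the operator $\Gamma(u,\theta)=e^{-\delta h(U)}$ is holomorphic for $|u_a|<3r$, and
$$\|\Gamma(u,\theta)\|\le e^{\delta/2}.\tag{6}$$

*Weyl expansion.* Take $\theta=0$. Bounds in this step may depend on $\delta,\lambda,\varepsilon$. By (5), $\mathcal N^{1/2}(h(U)+1)^{-1}$ is bounded uniformly in $u$. Since $\mathcal N^{-1/2}$ belongs to a Schatten class, $(h(U)+1)^{-k}$ is uniformly trace class for large $k$. Sectoriality bounds $(h(U)+1)^k\Gamma(u,0)$, so $\Gamma(u,0)$ is uniformly trace class as well.

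Write $\Gamma(u,0)=\sum_{|S|\text{ even}}\Gamma_S(u)\gamma_S$ and
$$g_S(\xi,u)=\operatorname{Tr}\big(\Gamma_S(u)e^{-i\xi\cdot R}\big).$$
Real shifts are conjugations by Weyl operators, so $g_S(\xi,u)=e^{i\xi\cdot u}g_S(\xi,0)$ for real $u$. By holomorphy this holds for complex $u$. The choice $u_a=-2ir\operatorname{sgn}\xi_a$ shows that $e^{2r|\xi|_1}g_S(\xi,0)$ is bounded. If $n$ is the number of oscillators in $X_x$, Weyl inversion gives
$$\Gamma(u,0)=(2\pi)^{-n}\sum_S\int e^{i\xi\cdot(R+u)}\gamma_S\,g_S(\xi,0)\,d\xi,\qquad|u_a|\le r.\tag{7}$$
In particular, $W^\delta$ has the form (3).

*Fermionic shifts.* Conjugation by the invertible matrix $\exp(\frac12\sum_a\theta_a\gamma_a)$ sends $\gamma_a$ to $\gamma_a+\theta_a$. It preserves the form domain, since $Q+\mathcal N$ is bosonic. It therefore sends $\Gamma(u,0)$ to $\Gamma(u,\theta)$. Applying it to (7), we find $W^\delta(\Phi+U)=\delta^{-1}(1-\Gamma(u,\theta))$. By (6), the real part is at least $\delta^{-1}(1-e^{\delta/2})\ge-1$. ∎

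### 3.3 Proof of Theorem 1.1

#### Choice of the parameters

Fix $\Delta'\in(m,\Delta)$, and take $r,\mu,C_0$ from Theorem 3.1 for the data $M+1,\Delta',\beta_0,m$. Put
$$H_0^\varepsilon=H_0-\varepsilon\sum_x(\mathcal N_x-1).$$
This changes $K_B$ by a diagonal matrix of norm $O(\varepsilon)$. By (1) and the lower bound on $K_B$, the Hamiltonian $H_0^\varepsilon$ is $(M+1,\Delta')$-free for small $\varepsilon$.

We have $0\le W_x^\delta\le h_x$. By Wick's rule and Lemma 2.1, the expectation of $h_x$ in the Gibbs state of $H_0^\varepsilon$ is at most $C(\varepsilon+\lambda)$. We fix $\varepsilon$ and then $\lambda_0$ so that this is at most 1 and Lemma 3.1 applies. Theorem 3.1 now applies to $H^\delta=H_0^\varepsilon+\sum_xW_x^\delta$ for all $\delta\le1$.

#### Removing the regularisation

As $\delta\downarrow0$, the operator $W^\delta_x$ increases to $h_x$. By monotone convergence of forms [S], $H^\delta$ converges in the strong resolvent sense to the form sum $H'$ of $H_0^\varepsilon$ and the $h_x$.

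All these operators dominate $H_0^\varepsilon$, which has compact resolvent, so the resolvents converge in norm. Also $\operatorname{Tr}e^{-sH^\delta}\le\operatorname{Tr}e^{-sH_0^\varepsilon}$ for $s>0$. Writing $e^{-sH^\delta}$ as a square shows that it converges in trace norm. The conclusions of Theorem 3.1 therefore hold for $H'$.

It remains to identify $H'$. By (2), Weyl operators act on the form domain of each summand with locally bounded norms. This action is strongly continuous, because it is so on the core $\mathcal S$. Hence the vectors $\int g(\xi)e^{i\xi\cdot R}\psi\,d\xi$, with $g\in C_c^\infty$ and $\psi$ in the form domain of $H'$, are dense in that domain. These vectors belong to $\mathcal S$. Thus $\mathcal S$ is a form core, and $H'=H+\varepsilon|\Lambda|$.

This proves statements 2 and 3 for Gibbs states.

#### The gap

Let $P_E$ be the spectral projections of $H$, with $P_0=P_{E_0}$ of rank $g$. Put $\bar A=g^{-1}\operatorname{Tr}(P_0A)$. Apply (4) to the pair $A^*,A$ at an integer time $t$, and let $\beta\to\infty$ through the integers. In Hilbert–Schmidt norm, we get
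$$\|P_0(A-\bar A)P_0\|_2^2+\sum_{E>E_0}e^{-t(E-E_0)}\|P_EAP_0\|_2^2\le4e^2g\|A\|_*^2e^{-mt}.$$

Letting $t\to\infty$ shows that $P_0AP_0\in\mathbb CP_0$, and that $P_EAP_0=0$ for $E_0<E<E_0+m$. Weyl monomials span a weakly dense algebra, so both facts hold for every bounded $A$. The first forces $g=1$, and the second excludes eigenvalues in $(E_0,E_0+m)$. Statements 2 and 3 for the ground state follow by letting $\beta\to\infty$. ∎

## 4. The forest expansion

We now work in the setting of Theorem 3.1. Put $m'=(m+\Delta)/2$ and take $\mu$ from Lemma 2.1. Note that $\min(\beta_0,\frac12)\le\tau\le1$.

### 4.1 Amplitudes

#### Vertices

The expansion has two kinds of vertices.

- A *cell* is a pair $v=(x,k)$, with $x\in\Lambda$ and $0\le k<\lceil\beta\rceil$. Its time is $t_v=k\tau$, and it is *active* during $[t_v,t_v+\tau)$. It carries $W_v=W_x$, and $I_v$ is the set of indices in $X_x$.
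- The two *sources* carry $A_v=A$ at time $t_v=t$, and $A_v=B$ at time $t_v=0$. Their index sets are $I_A$ and $I_B$.

Let $n_v=|I_v|$, and let $n_0=n_0(M)$ bound $n_v$ for all cells. A large number $r_0$ will be fixed in Section 5. We set
$$r=r_0n_0,\qquad C_0=r_0.$$

#### Replicas

Let $Y$ be a set of vertices, and $w$ a positive semidefinite matrix on $Y$ with unit diagonal. Choose unit vectors $e_v\in\mathbb R^N$, $N\ge2$, with $e_v\cdot e_{v'}=w_{vv'}$. On $N$ copies of the whole system, put
$$\mathbb H_0=\sum_{j=1}^NH_0^{(j)},\qquad\Phi^v=\sum_{j=1}^Ne_{v,j}\Phi^{(j)}.$$
In the Gibbs state of $\mathbb H_0$, the covariance between $\Phi^v$ and $\Phi^{v'}$ is $w_{vv'}G$. Rotations in $SO(N)$ are implemented by even unitaries, so each $\Phi^v$ is unitarily equivalent to $\Phi^{(1)}$.

#### Clocks

Let $F$ be a forest on $Y$, and $p_v$ the degree of $v$. A *decoration* $\omega$ assigns to each edge $\ell$:

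- an ordering $(\ell_+,\ell_-)$ of its ends with $t_{\ell_+}\ge t_{\ell_-}$,
- two indices $a_\ell^\pm\in I_{\ell_\pm}$, both bosonic or both fermionic,
- two numbers $\alpha_\ell^\pm\in[0,\tau]$.

The clock of $\ell$ is a copy of $\mathbb C^3$ with basis $|0\rangle,|1\rangle,|2\rangle$. The vector $|1\rangle$ is odd if the indices are fermionic, and all other basis vectors are even. We define
$$E_\ell^-=|1\rangle\langle0|,\qquad E_\ell^+=|2\rangle\langle1|,\qquad\Pi=\prod_{\ell\in F}|0\rangle\langle2|_\ell.$$
For $p_v\ge1$, put $\rho_v=r_0n_v/p_v$ and
$$U^v_a(s)=\rho_v\sum_{(\ell,\pm):\ \ell_\pm=v,\ a_\ell^\pm=a}\mathbf 1_{\{s-t_v\ge\alpha_\ell^\pm\}}\,E_\ell^\pm.\tag{8}$$
For $p_v=0$, put $U^v=0$ and $\rho_v=1$. The coefficients in (8) sum to at most $r_0n_v$.

The *amplitude* of the decorated forest is
$$\mathcal A(w,F,\omega)=Z_0^{-N}\operatorname{Tr}\Big[\Pi\;\mathcal T\Big\{e^{-\int_0^\beta(\mathbb H_0+\mathbb W(s))ds}\prod_{\text{sources }v\in Y}A_v\big(\Phi^v+U^v(t_v)\big)\Big\}\Big],\tag{9}$$
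where
$$\mathbb W(s)=\sum_{\text{cells }v\in Y\text{ active at }s}W_v\big(\Phi^v+U^v(s)\big).$$
The substitutions are made in (3). The symbol $\mathcal T$ inserts the sources at their times and places later times to the left. If $t=0$, it places $A$ to the left of $B$. The operator $\mathbb W(s)$ is bounded and piecewise constant in $s$. By Wick's rule, the amplitude does not depend on the choice of $N$ or of the $e_v$.

We write $Z(Y)$ for the amplitude with $w=\mathbf 1$ and no edges. If $Y$ contains all vertices, then
$$Z(Y)=Z_0^{-1}\operatorname{Tr}(e^{-(\beta-t)H}Ae^{-tH}B).$$

#### The measure on decorations

For a smooth function $g$ on $[0,\tau]^2$,
$$g(s,s')=g(0,0)+\int_0^s\partial_1g(\alpha,0)\,d\alpha+\int_0^{s'}\partial_2g(0,\alpha')\,d\alpha'+\int_0^s\!\!\int_0^{s'}\partial_1\partial_2g.$$
For each ordered edge and each pair of indices, this defines a complex measure $\sigma_\ell$ on $[0,\tau]^2$ with
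$$G_{a^+a^-}(t_{\ell_+}-t_{\ell_-}+s-s')=\int\mathbf 1_{\{s\ge\alpha^+\}}\mathbf 1_{\{s'\ge\alpha^-\}}\,d\sigma_\ell(\alpha^+,\alpha^-).\tag{10}$$
By Lemma 2.1, its total variation satisfies
$$\|\sigma_\ell\|\le Ce^{-m'|t_{\ell_+}-t_{\ell_-}|_\beta-2\mu|x_{a^+}-x_{a^-}|}.\tag{11}$$
We write $\int d\omega$ for the sum over orderings and indices, together with integration against $\prod_\ell d\sigma_\ell$.

Equation (10) uses the entire function $G$. The time-ordered covariance jumps at equal times, and it is the clocks that account for this jump.

### 4.2 Expansion over trees

The activity of a non-empty set of vertices is
$$\zeta(Y)=\sum_{T\text{ tree on }Y}\int_{[0,1]^T}dy\int d\omega\;\prod_{v\in Y}\rho_v^{-p_v}\;\mathcal A(w^T(y),T,\omega).\tag{12}$$

**Theorem 4.1.** *For every set $Y$ of vertices,*
$$Z(Y)=\sum_{\text{partitions }\{Y_1,\dots,Y_q\}\text{ of }Y}\ \prod_{i=1}^q\zeta(Y_i).$$

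**Proof.**

*Monomials.* Consider a time-ordered product of monomials in the fields. Assign each monomial to a vertex: a cell active at its time, or a source placed at its time. Let $f(w)$ be the Wick sum for this product, in which a contraction between vertices $v$ and $v'$ carries the extra factor $w_{vv'}$.

This is a polynomial in $w$. Its derivative $\partial_Ff(w)$ is the sum over pairings with one marked contraction between the two ends of each edge of $F$. Marked contractions carry no factor $w$.

For positive semidefinite $w$, replace each field $\Phi_a$ at vertex $v$ and time $s$ by $\Phi_a^v+U_a^v(s)$. Insert $\Pi$, and take the trace with the free evolution of $\mathbb H_0$, divided by $Z_0^N$. Call the result $f(w,F,\omega)$. We claim that
$$\partial_Ff(w)=\int d\omega\;\prod_v\rho_v^{-p_v}\,f(w,F,\omega).\tag{13}$$

To see this, expand the sums $\Phi_a^v+U^v_a$. The only word in $E_\ell^\pm$ with a non-zero matrix element $\langle2|\cdot|0\rangle$ is $E_\ell^+E_\ell^-$. A surviving term therefore replaces exactly one field at $\ell_+$ and one field at $\ell_-$ for each edge, and the first of these stands to the left of the second.

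Bring each such pair of clock operators together. They have the same parity as the fields they replace, so this produces exactly the sign that Wick's rule assigns to the marked contraction. The remaining fields give the Wick sum with factors $w$.

By (10), integration against $\sigma_\ell$ turns the two indicator functions into the covariance of the marked contraction. The factors $\rho_v$ cancel. Each marked contraction arises exactly once, with $\ell_+$ the vertex of its left field. This proves (13). Theorem 2.1 now gives
$$f(\mathbf 1)=\sum_F\int dy\int d\omega\;\prod_v\rho_v^{-p_v}\,f(w^F(y),F,\omega).\tag{14}$$

*Resummation.* Replace the monomials by Weyl monomials. Each integrand in (14) is then a Gaussian function of the parameters $\xi$ times a polynomial, so both sides are entire in $\xi$. Their Taylor coefficients agree by the previous step. Hence (14) holds for Weyl monomials.

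Integrate against the measures $\nu_S$ of (3), and sum the Dyson series of $Z(Y)$. At fixed $\Lambda$ and $\beta$, Hölder's inequality for traces and (3) bound the term of order $q$ by $b^{q+1}/q!$, for some finite $b$ independent of $y$ and $\omega$. All sums and integrals may therefore be exchanged, and
$$Z(Y)=\sum_F\int dy\int d\omega\;\prod_v\rho_v^{-p_v}\,\mathcal A(w^F(y),F,\omega).$$

*Factorisation.* The matrix $w^F$ vanishes between different trees of $F$, so we may give these trees disjoint sets of replicas. They also have different clocks. All cell operators are even, and only sources can be odd.

If some tree contains exactly one odd source, then its amplitude and that of the forest both vanish by parity. Otherwise (9) factorises over the trees without any sign. Grouping forests by the vertex sets of their trees proves the theorem. ∎

## 5. Absolute convergence

### 5.1 Bound on the amplitudes

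**Lemma 5.1.** *For every decorated tree on $Y$,*
$$|\mathcal A(w,T,\omega)|\le(3e)^{|Y|}\prod_{\text{sources }v\in Y}\|A_v\|_*.$$
*Moreover $\zeta(\{v\})\ge e^{-1}$ for every cell $v$.*

**Proof.** We first show that every cell satisfies
$$\operatorname{Re}W_v(\Phi^v+U^v(s))\ge-1.\tag{15}$$

Each edge at $v$ contributes just one of its two clock operators to $U^v(s)$. Call it $E_\ell$, and call its coefficient $c_\ell$. Since $E_\ell^2=0$, the fermionic components $\theta_a$ of $U^v(s)$ satisfy $\{\theta_a,\theta_b\}=0$. Their norms are at most $r$.

For each bosonic edge at $v$, introduce a variable $z_\ell$ on the unit circle, with normalised measure $dz_\ell$. Let $u(z)$ be the bosonic part of $U^v(s)$ with $E_\ell$ replaced by $z_\ell$. Then $(u(z),\theta)$ is a shift of size $r$. The matrices
$$k_\ell(z_\ell)=1+\bar z_\ell E_\ell+z_\ell E_\ell^*$$
are positive semidefinite, and for every number $b$,
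$$\int e^{bc_\ell z_\ell}k_\ell(z_\ell)\,dz_\ell=1+bc_\ell E_\ell=e^{bc_\ell E_\ell}.$$
Inserting this in (3) gives
$$W_v(\Phi^v+U^v(s))=\int W_v\big(R^v+u(z),\gamma^v+\theta\big)\otimes\bigotimes_\ell k_\ell(z_\ell)\;dz.$$
The first factor has real part at least $-1$, by $r$-stability and the unitary equivalence of $\Phi^v$ with $\Phi^{(1)}$. The second is positive semidefinite and has mean 1. This proves (15).

Now cut $[0,\beta]$ at the source times and at the jumps of $\mathbb W$. On an interval of length $s$ with $q$ active cells, (15) gives $\|e^{-s'\mathbb W}\|\le e^{s'q}$ for all $s'\ge0$. Trotter's formula, Hölder's inequality and the lower semicontinuity of Schatten norms yield
$$\|e^{-s(\mathbb H_0+\mathbb W)}\|_{\beta/s}\le e^{sq}\,\big(3^{|Y|-1}Z_0^N\big)^{s/\beta}.$$
Here $3^{|Y|-1}$ is the dimension of the clock space. The products $sq$ sum to at most $\tau|Y|\le|Y|$.

For a source, $\|U^v_a\|\le r_0n_v$ gives $\|A_v(\Phi^v+U^v)\|\le\|A_v\|_*$. One more application of Hölder's inequality to (9) proves the first claim.

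For the second claim, note that
$$\zeta(\{v\})=Z_0^{-1}\operatorname{Tr}\big(e^{-(\beta-\tau)H_0}e^{-\tau(H_0+W_v)}\big).$$
Compute this trace in an eigenbasis of $H_0$. Apply Jensen's inequality to each diagonal element, and then to the thermal average. This gives $\zeta(\{v\})\ge e^{-\tau\langle W_v\rangle_0}\ge e^{-1}$. ∎

### 5.2 Sum over trees

Locate a cell $(x,k)$ at the point $x$, and a source at its support. Put
$$d(v,v')=m|t_v-t_{v'}|_\beta+\mu\operatorname{dist}(v,v').$$
Let $d(Y)$ be the smallest total $d$-length of a tree on $Y$. We normalise the activities by
$$\hat\zeta(Y)=\zeta(Y)\prod_{\text{cells }v\in Y}\zeta(\{v\})^{-1}\prod_{\text{sources }v\in Y}\|A_v\|_*^{-1}.$$

**Lemma 5.2.** *If $r_0$ is large enough in terms of $M,\Delta,m,\beta_0$, then for every vertex $v$,*
$$\sum_{Y\ni v,\ |Y|\ge2}|\hat\zeta(Y)|\,e^{|Y|+d(Y)}\le\tfrac12.$$

**Proof.** With the constant $C$ of (11), define
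$$\kappa(v,v')=\frac{2C\,e^{d(v,v')}}{n_vn_{v'}}\sum_{a\in I_v,\ b\in I_{v'}}e^{-m'|t_v-t_{v'}|_\beta-2\mu|x_a-x_b|}.$$
We have $m'>m$ and $\operatorname{dist}(v,v')\le|x_a-x_b|+2M$. Since $\Lambda$ has polynomial growth and $\tau$ is bounded below, $\sum_{v'}\kappa(v,v')\le C_1$. The sums over $a$ and $b$ are averages, so $C_1$ does not depend on the sources.

For a tree on $n\ge2$ vertices,
$$\prod_v\rho_v^{-p_v}=\prod_vp_v^{p_v}\prod_\ell\frac1{r_0^2\,n_{\ell_+}n_{\ell_-}},\qquad\prod_vp_v^{p_v}\le e^{2n}\prod_vp_v!.$$
Combining (11), (12) and Lemma 5.1, we get for $|Y|=n$
$$|\hat\zeta(Y)|\,e^{n+d(Y)}\le(3e^5)^n\sum_{T\text{ on }Y}\ \prod_vp_v!\ \prod_{\ell\in T}\frac{\kappa(\ell)}{r_0^2}.$$

Label the $n-1$ vertices other than $v$, which brings a factor $1/(n-1)!$. For a fixed labelled tree, summing over these vertices from the leaves inward costs at most $(C_1/r_0^2)^{n-1}$.

By Cayley's formula, there are $(n-2)!/\prod_i(p_i-1)!$ trees with given degrees. There are at most $4^n$ degree sequences, and each has $\prod_ip_i\le2^n$. Hence $\sum_T\prod_ip_i!\le(n-2)!\,8^n$. The sum in the lemma is therefore at most
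$$\sum_{n\ge2}(24e^5)^n(C_1/r_0^2)^{n-1},$$
which is below $\frac12$ for large $r_0$. ∎

### 5.3 Proof of Theorem 3.1

Take as polymers the sets of at least two vertices, together with the two one-element sets of sources. Give each source a complex variable with $|z_v|\le1/(2e)$, and set
$$z(Y)=\hat\zeta(Y)\prod_{\text{sources }v\in Y}z_v.$$
A single source has $|\hat\zeta|\le1$. By Lemma 5.2, the hypothesis of Theorem 2.2 holds.

By Theorem 4.1, $\Xi$ equals a positive constant times
$$1+\frac{z_A\langle A\rangle}{\|A\|_*}+\frac{z_B\langle B\rangle}{\|B\|_*}+\frac{z_Az_B}{\|A\|_*\|B\|_*}\,\frac{\operatorname{Tr}(e^{-(\beta-t)H}Ae^{-tH}B)}{\operatorname{Tr}e^{-\beta H}}.$$
The left side of (4) is thus $\|A\|_*\|B\|_*\,|\partial_{z_A}\partial_{z_B}\log\Xi|$ at $z_A=z_B=0$.

Only clusters containing both sources contribute to this derivative. The minimal trees of the polymers in such a cluster contain a simple path from $A$ to $B$. The interior vertices of this path are cells, which are located at single points. The triangle inequality then gives $\sum_{Y\in\mathcal C}d(Y)\ge d(A,B)$.

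Theorem 2.2, applied with the polymer $\{A\}$, bounds the sum over these clusters by $e^{-d(A,B)}$. Cauchy's estimate in $z_A$ and $z_B$ gives the factor $(2e)^2$ and proves (4).

For the last assertion, keep only the source $A$, so that $\langle A\rangle=\|A\|_*\,\partial_{z_A}\log\Xi$ at $z_A=0$. Clusters with no cell located in $\Lambda'$ have the same weight in the two models. In each model, the other clusters containing $A$ contribute at most $e^{-\mu\operatorname{dist}(A,\Lambda')}$. Cauchy's estimate gives the stated bound. This completes the proof of Theorem 3.1, and hence of Theorem 1.1. ∎

## 6. Further discussions

Theorem 3.1 also applies directly to non-polynomial interactions, such as a weak Josephson term $g\cos(\xi\cdot R)$. It does require analyticity under translations of the fields, so it says nothing about arbitrary non-smooth bounded perturbations.

Beyond degree four, condition (2) is a real restriction, and we do not know whether a lower bound on each $V_x$ is enough. Acoustic phonons are excluded by the gap assumption on $H_0$. We have also not tried to find the optimal rate at which the bound on the gap approaches $\Delta$ as $\lambda\to0$.
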